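# The spherical maximal operator on Sobolev spaces: the sharp range of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2004 Hajłasz and Onninen asked whether the spherical maximal operator $S$ on $\mathbb R^n$ obeys Sobolev bounds for $1<p\le n/(n-1)$, where it is unbounded on $L^p$. We answer the question for every exponent and every $n\ge2$. For $1\le p<\infty$, the inequality $\|\nabla Sf\|_p\le C\|\nabla f\|_p$ holds if and only if $p>(2n-1)/(2n-2)$. The same is true for the local spherical maximal operator on any nonempty open set.

## 1. Introduction

Let $n\ge2$, let $\sigma$ be normalized surface measure on $\mathbb S^{n-1}$, and put
$$A_tg(x)=\int g(x+t\omega)\,d\sigma(\omega).$$
For an open set $\Omega\subset\mathbb R^n$ let $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$, with $d=\infty$ if $\Omega=\mathbb R^n$. Define
$$S_\Omega f(x)=\sup_{0<t<d(x)}A_t|f|(x),\qquad S=S_{\mathbb R^n}.$$
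Spherical means of Sobolev functions are defined by traces. By the divergence theorem, $A_tg(x)$ is the average of $g(y)+\frac1n(y-x)\cdot\nabla g(y)$ over $B(x,t)$. Hence, with $M$ the Hardy–Littlewood maximal operator,
$$|A_tg(x)|\le M(1_\Omega g)(x)+t\,M(1_\Omega\nabla g)(x),\qquad 0<t<d(x).\tag{1.1}$$

### Previous results

Stein [14] and Bourgain [1] proved that $S$ is bounded on $L^p$ exactly when $p>n/(n-1)$. Hajłasz and Onninen [7] deduced that $S_\Omega$ is bounded on $W^{1,p}(\Omega)$ in that range. They gave a counterexample for $p=1$ and asked what happens for $1<p\le n/(n-1)$ [7, Question 2].

For these exponents $Sf$ need not lie in $L^p(\mathbb R^n)$, since it decays like $|x|^{1-n}$ when $f$ is a bump function. The question therefore concerns the gradient. Hajłasz and Liu [4] formulate it as follows: is $S$ bounded from $W^{1,p}(\mathbb R^n)$ to
$$\dot W^{1,p}=\{g\in L^{np/(n-p)}:\nabla g\in L^p\}$$
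for all $1<p<n$? They give evidence for a positive answer in [4, 5], and state it as a conjecture in [6]. The problem is also Question 5 in Carneiro's survey [2]. To our knowledge, the answer was not known for any $p\in(1,n/(n-1)]$ in any dimension.

The companion Question 1 of [7], on the Hardy–Littlewood operator at $p=1$, is the subject of the recent preprints [9, 12]. We do not use them.

### New results

Throughout the paper,
$$p_0=\frac{2n-1}{2n-2},\qquad q=\frac n{n-1}=2p_0-1.$$

**Theorem 1.** *Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a nonempty open set, possibly $\mathbb R^n$.*

*(a) If $p_0<p<\infty$ and $f\in W^{1,p}(\Omega)$, then $S_\Omega f\in W^{1,p}_{\rm loc}(\Omega)$ and*
$$\|\nabla S_\Omega f\|_{L^p(\Omega)}\le C(n,p)\,\|\nabla f\|_{L^p(\Omega)}.$$

*(b) If $1\le p\le p_0$, there is no constant $C$ such that $\|\nabla S_\Omega f\|_{L^p(\Omega)}\le C\|f\|_{W^{1,p}(\Omega)}$ for all nonnegative $f\in C_c^\infty(\Omega)$.*

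Thus the conjectured bound holds on the upper half of the range in question. It fails on the lower half, including the midpoint $p_0$.

**Corollary 2.** *For $1<p<n$, the operator $S:W^{1,p}(\mathbb R^n)\to\dot W^{1,p}$ is bounded if and only if $p>p_0$. For bounded nonempty $\Omega$ and $1\le p<\infty$, the operator $S_\Omega$ is bounded on $W^{1,p}(\Omega)$ if and only if $p>p_0$.*

Indeed, the $L^{np/(n-p)}$ bound follows from the Sobolev and Stein–Bourgain theorems, and the $L^p(\Omega)$ bound follows from (1.1).

### Method

Like Carneiro and Moreira [3], we differentiate a maximal function at an optimal radius, as in Luiro [10]. They control the derivative by a bilinear maximal estimate that holds beyond the range given by linear theory.

Our operator is not bilinear, but its gradient behaves as if it were. At an optimal radius the radial derivative of the mean vanishes. We may therefore add any vector multiple of it to the gradient, and so cancel the contribution of any one point of the sphere. A large gradient then requires two interacting parts of the sphere. Section 2 makes this precise at every scale, and Sections 3 and 4 prove the resulting bilinear estimate.

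Two further ideas are borrowed. The use of convex level sets to bound weighted spherical means in $L^1$ comes from Ramos, Saari and Weigt [13]. Energy flux through a light cone is a classical tool for null forms; see for example [8].

### Conventions and quoted estimates

Functions are real valued. Implicit constants may depend on $n$, on the exponents, and on fixed smooth functions. They never depend on $\Omega$ or on the parameters $\delta,\lambda$ below.

Let $P_\lambda$, $\lambda\in2^{\mathbb Z}$, be smooth radial Littlewood–Paley projections to $\{\lambda/2\le|\xi|\le2\lambda\}$ that sum to the identity. For a smooth scalar or vector function $\chi$ on $\mathbb S^{n-1}$, write
$$A_t^\chi g(x)=\int\chi(\omega)g(x+t\omega)\,d\sigma(\omega).$$
If $\hat g$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$, then
$$\|A^\chi_tg\|_2\lesssim\lambda^{-(n-1)/2}\|g\|_2\qquad(1/4\le t\le4),\tag{1.2}$$
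$$\Big(\int_{1/2}^3\|A_t^\chi g\|_4^4\,dt\Big)^{1/4}\lesssim\lambda^{-1/3}\|g\|_4.\tag{1.3}$$

Both estimates are trivial for $\lambda\le1$. Estimate (1.2) follows from the stationary phase formula $\widehat{\chi\sigma}(\xi)=\sum_\pm e^{\pm i|\xi|}a_\pm(\xi)$, valid away from the origin with symbols $a_\pm$ of order $-(n-1)/2$. For $n\ge3$, (1.3) follows by interpolating (1.2) with the trivial $L^\infty$ bound.

For $n=2$ we use the local smoothing theorem of Mockenhaupt, Seeger and Sogge [11]. It states that, for a symbol $a(t,\xi)$ of order zero and any $\gamma>1/8$, the operator
$$g\mapsto\int e^{i(x\cdot\xi\pm t|\xi|)}a(t,\xi)\hat g(\xi)\,d\xi$$
maps $W^{\gamma,4}(\mathbb R^2)$ to $L^4(\mathbb R^2\times[1/2,3])$. Taking $\gamma=1/6$ gives (1.3).

## 2. A pointwise bound for the gradient

For a scalar or vector function $h$ on an interval $I$, let $h_I$ be its mean and set
$$\operatorname{osc}_Ih=\frac1{|I|^2}\int_I\int_I|h(t)-h(t')|\,dt\,dt'.$$
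This is a seminorm, and $\operatorname{osc}_Ih\le2|h|_I$. For $J\subset I$,
$$\operatorname{osc}_Jh\le\frac{|I|^2}{|J|^2}\operatorname{osc}_Ih,\qquad |h_J-h_I|\le\frac{|I|}{|J|}\operatorname{osc}_Ih.\tag{2.1}$$

For $F\in L^1_{\rm loc}(\mathbb R^n;\mathbb R^n)$ and a vector $v$ with $|v|\le1$, define
$$\Phi_vF(x,t)=\int(\omega+v)\,\big(\omega\cdot F(x+t\omega)\big)\,d\sigma(\omega).$$
For each $x$ this is locally integrable in $t>0$. Let $0<\delta\le1/16$ and $I(r,\delta)=[(1-\delta)r,(1+\delta)r]$. We use two maximal operators:
$$\mathcal O_\delta F(x)=\sup_{r>0}\ \inf_{|v|\le1}\ \operatorname{osc}_{I(r,\delta)}\Phi_vF(x,\cdot),$$
$$\mathcal L_\delta F(x)=\sup_{r>0}\ \sup_{|v|\le1}\ \operatorname{osc}_{I(r,\delta)}\Phi_vF(x,\cdot).$$
The oscillations are continuous in $(x,r,v)$, so both functions are measurable. When $\Omega$ is bounded we also set
$$\mathcal E_\delta F(x)=\operatorname{osc}_{[(1-\delta)d(x),\,d(x)]}\Phi_{\nabla d(x)}F(x,\cdot)$$
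for almost every $x\in\Omega$, and $\mathcal E_\delta F=0$ outside $\Omega$.

**Proposition 3.** *Let $\Omega$ be bounded, let $0\le f\in C_c^\infty(\mathbb R^n)$, and let $F=1_\Omega\nabla f$. Then $S_\Omega f$ is Lipschitz, and almost everywhere in $\Omega$,*
$$|\nabla S_\Omega f|\lesssim MF+\sum_{j\ge4}\big(\mathcal O_{2^{-j}}F+\mathcal E_{2^{-j}}F\big).$$

*Proof.* The function $S_\Omega f(x)=\max_{0\le\theta\le1}A_{\theta d(x)}f(x)$ is a maximum of uniformly Lipschitz functions. Fix $x\in\Omega$ at which $S_\Omega f$ and $d$ are differentiable, and a maximizing radius $r\in[0,d(x)]$.

If $r=0$, then $S_\Omega f-f\ge0$ vanishes at $x$, so $|\nabla S_\Omega f(x)|=|\nabla f(x)|\le MF(x)$. Assume from now on that $r>0$.

*Step 1: the derivative at the optimal radius.* Put
$$u(t)=\partial_tA_tf(x),\qquad V(t)=\int\omega\,\big(\omega\cdot\nabla f(x+t\omega)\big)\,d\sigma(\omega).$$
These functions are continuous, and $\Phi_vF(x,t)=V(t)+vu(t)$ for $0<t<d(x)$.

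For $z$ near $x$ we have $S_\Omega f(z)\ge A_{r+d(z)-d(x)}f(z)$, with equality at $z=x$. Hence
$$\nabla S_\Omega f(x)=A_r\nabla f(x)+u(r)\nabla d(x).$$
Differentiating the identity
$$\int_{B(x,t)}\nabla f=|\mathbb S^{n-1}|\,t^{n-1}\int\omega f(x+t\omega)\,d\sigma(\omega)$$
in $t$ shows that $A_r\nabla f(x)-V(r)$ is $\frac{n-1}n$ times the average of $\nabla f$ over $B(x,r)$. Therefore
$$|\nabla S_\Omega f(x)|\le MF(x)+|V(r)+u(r)\nabla d(x)|.\tag{2.2}$$

*Step 2: maximality at each scale.* Let $I\subset[0,d(x)]$ be an interval centered at $r$. Since $r$ is a maximizer, the means $u_-$ and $u_+$ of $u$ over the left and right halves of $I$ satisfy $u_-\ge0\ge u_+$. Thus
$$|u_I|=\tfrac12|u_-+u_+|\le\tfrac12(u_--u_+)\le\operatorname{osc}_Iu.\tag{2.3}$$

*Step 3: telescoping.* For $j\ge5$ let $J_j=I(r,2^{-j})\cap[0,d(x)]$. These intervals are nested, and $2^{-j}r\le|J_j|\le4|J_{j+1}|$. Call $j$ *interior* if $J_j=I(r,2^{-j})$.

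For interior $j$, let $v_j$ minimize $\operatorname{osc}_{J_j}(V+vu)$ over $|v|\le1$. For all other $j$, let $v_j=\nabla d(x)$. Set
$$\beta_j=\operatorname{osc}_{J_j}(V+v_ju),\qquad m_j=(V+v_ju)_{J_j}.$$
If $j$ is interior, then $\beta_j\le\mathcal O_{2^{-j}}F(x)$. Otherwise $(1+2^{-j})r>d(x)$. Then $J_j$ is contained in $[(1-2^{1-j})d(x),d(x)]$ and fills at least a quarter of it, so $\beta_j\le16\,\mathcal E_{2^{1-j}}F(x)$ by (2.1).

Now write
$$m_{j+1}-m_j=\big[(V+v_ju)_{J_{j+1}}-(V+v_ju)_{J_j}\big]+(v_{j+1}-v_j)\,u_{J_{j+1}}.$$
The bracket has norm at most $4\beta_j$. If $j+1$ is not interior, neither is $j$, and the last term vanishes. If $j+1$ is interior, (2.3) and (2.1) give
$$|v_{j+1}-v_j|\,|u_{J_{j+1}}|\le\operatorname{osc}_{J_{j+1}}\big((v_{j+1}-v_j)u\big)\le\beta_{j+1}+16\beta_j.$$

Finally, $|m_5|\lesssim MF(x)$ and $m_j\to V(r)+u(r)\nabla d(x)$. The limit holds because $u(r)=0$ if $r<d(x)$, while every $v_j$ equals $\nabla d(x)$ if $r=d(x)$. Summing over $j$ and using (2.2) proves the proposition. ∎

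## 3. An estimate on cones

For $y,z\in\mathbb R^n$ and $s\ge0$, the set
$$\{x:|x-z|\ge|x-y|+s\}\tag{3.1}$$
is convex. Indeed, its defining inequality is equivalent to $|x-z|^2-|x-y|^2-s^2\ge2s|x-y|$, and the left side is affine in $x$.

**Lemma 4.** *Let $\psi:\mathbb R^n\to\mathbb R$ be Lipschitz and let $J$ be an interval. Suppose that for each $s\in J$ one of the sets $\{\psi\le s\}$, $\{\psi\ge s\}$ is convex. Then for every ball $B$ of radius $4$,*
$$\int_{B\cap\{\psi\in J\}}|\nabla\psi|\lesssim|J|.$$

*Proof.* By the coarea formula, the left side equals $\int_J\operatorname{Per}(\{\psi\le s\};B)\,ds$. For almost every $s$ the two sets are complementary up to a null set, so they have the same perimeter in $B$. The perimeter in $B$ of a convex set is at most the area of $\partial B$. ∎

For $a\in\mathbb R^n$ and $1/2\le|x-a|\le3$, define
$$T_aF(x)=\operatorname{osc}_{[\,|x-a|-4\delta,\ |x-a|+4\delta\,]}\ \Phi_{(x-a)/|x-a|}F(x,\cdot).$$
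Set $T_aF(x)=0$ for all other $x$. This operator uses spheres passing close to $a$, with a weight $\omega+v$ that vanishes in the direction of $a$.

**Proposition 5.** *For $q=n/(n-1)$, uniformly in $a$ and $0<\delta\le1/16$,*
$$\|T_aF\|_q^q\lesssim\delta\,\|F\|_q^q.$$

*Proof.* By translation, take $a=0$. Let $D=\{1/2\le|x|\le3\}$. For a smooth scalar function $\chi$, a Schwartz function $g$, $x\in D$ and $|\tau|\le1/4$, put
$$R^\chi_\tau g(x)=\int\Big(\omega+\frac x{|x|}\Big)\chi(\omega)\,g\big(x+(|x|+\tau)\omega\big)\,d\sigma(\omega).$$

*Step 1: an $L^1$ bound.* We claim that
$$\|R^\chi_\tau g\|_{L^1(D)}\lesssim\|g\|_1.\tag{3.2}$$
Let $\psi_y(x)=|x-y|-|x|$. If $y=x+(|x|+\tau)\omega$, then
$$\psi_y(x)=\tau,\qquad\nabla\psi_y(x)=-\Big(\omega+\frac x{|x|}\Big),\qquad|x-y|\ge\frac14.$$
For an interval $J\subset[-1/4,1/4]$, polar coordinates about $x$ and Fubini's theorem give
$$\int_J\|R^\chi_\tau g\|_{L^1(D)}\,d\tau\lesssim\int|g(y)|\int_{D\cap\{\psi_y\in J\}}|\nabla\psi_y(x)|\,dx\,dy.$$
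By (3.1), Lemma 4 applies to $\psi_y$, so the right side is $\lesssim|J|\,\|g\|_1$. The integrand on the left is continuous in $\tau$. Shrinking $J$ to a point proves (3.2).

*Step 2: an $L^2$ bound.* Suppose $\hat g$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$. We claim that
$$\|R^\chi_\tau g\|_{L^2(D)}\lesssim\lambda^{-(n-1)/2}\|g\|_2.\tag{3.3}$$
Set $w(x,t)=A_t^\chi g(x)$ and $W(x,t)=A_t^{\omega\chi}g(x)$. The spherical gradient $\nabla_{\mathbb S}$ satisfies
$$\nabla_{\mathbb S}[g(x+t\omega)]=t\big(\nabla g-\omega(\omega\cdot\nabla g)\big)(x+t\omega),\qquad\int\nabla_{\mathbb S}h\,d\sigma=(n-1)\int\omega h\,d\sigma.$$
Integrating by parts on the sphere, we obtain
$$\partial_tw=\operatorname{div}_xW,\qquad\partial_tW=\nabla_xw+H,$$
where $H=t^{-1}A_t^{\tilde\chi}g$ and $\tilde\chi=\nabla_{\mathbb S}\chi-(n-1)\omega\chi$. The energy density $e=w^2+|W|^2$ therefore satisfies
$$\partial_te=2\operatorname{div}_x(wW)+2W\cdot H.$$

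Let $\phi(x)=\min\{4,\max\{1/4,|x|+\tau\}\}$. This function is $1$-Lipschitz and equals $|x|+\tau$ on $D$. Integrating the energy identity over $\{(x,t):1/4<t<\phi(x)\}$ gives
$$\int\big(e+2w\,W\cdot\nabla\phi\big)(x,\phi(x))\,dx=\int e(x,\tfrac14)\,dx+2\int\!\!\int_{1/4}^{\phi(x)}W\cdot H\,dt\,dx.$$
By (1.2), the right side is $\lesssim\lambda^{-(n-1)}\|g\|_2^2$. The integrand on the left equals
$$|W+w\nabla\phi|^2+(1-|\nabla\phi|^2)w^2.$$
It is nonnegative, and it equals $|R^\chi_\tau g|^2$ almost everywhere on $D$. This proves (3.3).

*Step 3: interpolation.* We have $1/q=(1-\theta)+\theta/2$ with $\theta=2/n$, and $\theta(n-1)/2=1/q$. So (3.2), (3.3) and the Riesz–Thorin theorem give
$$\|R^\chi_\tau P_\lambda g\|_{L^q(D)}\lesssim\lambda^{-1/q}\|g\|_q.$$
Since $\partial_\tau R_\tau^\chi g=\sum_iR_\tau^{\omega_i\chi}\partial_ig$, the operator $\partial_\tau R_\tau^\chi P_\lambda$ obeys the same bounds with an extra factor $\lambda$. Hence
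$$\|R^\chi_\tau g-R^\chi_{\tau'}g\|_{L^q(D)}\lesssim\sum_{\lambda\in2^{\mathbb Z}}\lambda^{-1/q}\min\{1,\lambda|\tau-\tau'|\}\,\|g\|_q\lesssim|\tau-\tau'|^{1/q}\|g\|_q.$$

For a Schwartz field $F=(F_1,\dots,F_n)$ we have $\Phi_{x/|x|}F(x,|x|+\tau)=\sum_iR_\tau^{\omega_i}F_i(x)$. Average over $\tau,\tau'\in[-4\delta,4\delta]$ and apply Minkowski's inequality to get $\|T_0F\|_q\lesssim\delta^{1/q}\|F\|_q$. This extends to all $F\in L^q$ by density, because $T_0$ is sublinear and $T_0F\le C_\delta\|F\|_q1_D$. ∎

## 4. Radii in one dyadic interval

For $k\in\mathbb Z$, define $\mathcal O^k_\delta$ and $\mathcal L^k_\delta$ by restricting the supremum to $2^k\le r\le2^{k+1}$. Let $\mathcal E^k_\delta F=1_{\{2^k\le d<2^{k+1}\}}\mathcal E_\delta F$. We also use the annular averages
$$N_rF(x)=\frac1{2\delta r}\int_{I(r,\delta)}A_t|F|(x)\,dt\lesssim\frac1{\delta r^n}\int_{|y-x|\in I(r,\delta)}|F(y)|\,dy.\tag{4.1}$$
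For every $|v|\le1$,
$$\operatorname{osc}_{I(r,\delta)}\Phi_vF(x,\cdot)\le4N_rF(x).\tag{4.2}$$

The next proposition is where $p_0$ appears. The large values of $F$ select the vertex of a cone, and Proposition 5 is applied on that cone to the remaining values.

**Proposition 6.** *Uniformly in $k$, $\delta$ and $\alpha>0$,*
$$|\{\mathcal O^k_\delta F>\alpha\}|\lesssim\alpha^{-p_0}\|F\|_{p_0}^{p_0}.$$

*Proof.* By dilation and homogeneity, take $k=0$ and $\alpha=20$. We first prove the bilinear bound
$$|\{\mathcal O^0_\delta F>20\}|\lesssim\big(\|F\|_{p_0}^{p_0}\big)^2.\tag{4.3}$$
For $i\in\mathbb Z$ write $F^{>i}=F1_{\{|F|>2^i\}}$ and $F^{\le i}=F-F^{>i}$.

Suppose $\mathcal O^0_\delta F(x)>20$. Choose $r\in[1,2]$ such that $\operatorname{osc}_{I(r,\delta)}\Phi_vF(x,\cdot)>20$ for all $|v|\le1$. By (4.2), $N_rF(x)>5$. As $i$ runs from $-\infty$ to $\infty$, the number $N_rF^{>i}(x)$ decreases from $N_rF(x)$ to $0$. So there is an integer $i$ with
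$$N_rF^{>i-1}(x)>1\ge N_rF^{>i}(x).$$

Let $a$ be any point with $|x-a|\in I(r,\delta)$. Then $1/2\le|x-a|\le3$. Moreover, $I(r,\delta)$ is contained in $[|x-a|-4\delta,|x-a|+4\delta]$ and fills at least a quarter of it. Taking $v=(x-a)/|x-a|$ and using (4.2) and (2.1), we get
$$20<4N_rF^{>i}(x)+16\,T_aF^{\le i}(x).$$
Thus $T_aF^{\le i}(x)>1$ for every such $a$. By (4.1),
$$1<N_rF^{>i-1}(x)\lesssim\delta^{-1}\int|F^{>i-1}(a)|\,\big(T_aF^{\le i}(x)\big)^q\,da.$$

Sum the right side over all $i\in\mathbb Z$ and integrate in $x$. Proposition 5 cancels the factor $\delta^{-1}$, and we obtain
$$|\{\mathcal O^0_\delta F>20\}|\lesssim\sum_i\|F^{>i-1}\|_1\,\|F^{\le i}\|_q^q.$$
Since $q-p_0=p_0-1$, we have $\|F^{\le i}\|_q^q\le2^{i(p_0-1)}\|F\|_{p_0}^{p_0}$. Summing a geometric series at each point gives
$$\sum_i2^{i(p_0-1)}\|F^{>i-1}\|_1\lesssim\|F\|_{p_0}^{p_0}.$$
This proves (4.3).

On a unit cube $Q$, the function $\mathcal O^0_\delta F$ depends only on $F1_{7Q}$. Put $X_Q=\int_{7Q}|F|^{p_0}$. Then (4.3) gives
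$$|\{x\in Q:\mathcal O^0_\delta F(x)>20\}|\lesssim\min\{1,X_Q^2\}\le X_Q.$$
Summing over a tiling by unit cubes finishes the proof. ∎

**Lemma 7.** *Uniformly in $k$, $\delta$ and bounded $\Omega$, we have $\|\mathcal E^k_\delta F\|_1\lesssim\|F\|_1$.*

*Proof.* After dilating $\Omega$, take $k=0$. Let $\psi_y(x)=|x-y|-d(x)$. For $s\ge0$, the set $\{\psi_y\le-s\}$ is the intersection of the sets (3.1) over $z\notin\Omega$, so it is convex. Also $\nabla\psi_y(x)=-(\omega+\nabla d(x))$, where $\omega=(y-x)/|y-x|$.

Bounding the oscillation by twice the mean absolute value gives
$$\mathcal E^0_\delta F(x)\lesssim\delta^{-1}\int_{B(x,2)}|F(y)|\,|\nabla\psi_y(x)|\,1_{\{-2\delta\le\psi_y(x)\le0\}}\,dy.$$
Integrate in $x$ and apply Lemma 4 with $J=[-2\delta,0]$. ∎

## 5. Proof of Theorem 1(a)

In this section $(\mathcal T,s)$ denotes either $(\mathcal O_\delta,p_0)$ or $(\mathcal E_\delta,1)$, so that $\mathcal T=\sup_k\mathcal T^k$. The operator $\mathcal O_\delta$ need not be subadditive. In both cases, however, the definitions give
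$$\mathcal T^k(F+G)\le\mathcal T^kF+8\sup_{2^k\le r\le2^{k+1}}N_rG,\tag{5.1}$$
$$\mathcal T(F+G)\le\mathcal TF+4\mathcal L_\delta G.\tag{5.2}$$

**Lemma 8.** *For all $\alpha>0$, $\ |\{\mathcal TF>\alpha\}|\lesssim\log(1/\delta)\,\alpha^{-s}\|F\|_s^s$.*

*Proof.* Let $\{Q\}$ be the maximal dyadic cubes on which the mean of $|F|$ exceeds $\alpha$. These means are at most $2^n\alpha$, and $\sum|Q|\le\alpha^{-s}\|F\|_s^s$. Almost everywhere off the cubes, $|F|\le\alpha$.

Let $F^{(k)}$ be the restriction of $F$ to the union of those cubes whose side length satisfies $\delta2^k<\ell(Q)\le2^k$. Each cube is used for $O(\log(1/\delta))$ values of $k$, so
$$\sum_k\|F^{(k)}\|_s^s\lesssim\log(1/\delta)\,\|F\|_s^s.$$

Let $x\notin\bigcup9Q$ and $2^k\le r\le2^{k+1}$, and consider the annulus $\{y:|y-x|\in I(r,\delta)\}$. A cube with $\ell(Q)>2^k$ is at distance more than $2r$ from $x$, so it misses the annulus. The cubes with $\ell(Q)\le\delta2^k$ that meet the annulus lie in its $\sqrt n\,\delta r$-neighborhood, which has volume $O(\delta r^n)$. By (4.1), it follows that $N_r(F-F^{(k)})(x)\lesssim\alpha$.

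By (5.1), there is a constant $C=C(n)$ such that
$$\{\mathcal TF>C\alpha\}\subset\bigcup9Q\ \cup\ \bigcup_k\{\mathcal T^kF^{(k)}>\alpha\}.$$
Apply Proposition 6 or Lemma 7 to each $F^{(k)}$, sum over $k$, and replace $\alpha$ by $\alpha/C$. ∎

**Lemma 9.** $\|\mathcal L_\delta F\|_4\lesssim\delta^{1/12}\|F\|_4$.

*Proof.* For smooth $h$, Hölder's inequality gives
$$\operatorname{osc}_Ih\le\min\big\{2|I|^{-1/4}\|h\|_{L^4(I)},\ |I|^{3/4}\|h'\|_{L^4(I)}\big\}.$$
The components of $\Phi_vF$ are linear combinations, with bounded coefficients, of finitely many fixed averages $A_t^\chi F_i$. Their $t$-derivatives are averages of the same type applied to first derivatives of $F$. Hence (1.3) gives
$$\|\mathcal L^0_\delta P_\lambda F\|_4\lesssim c_\lambda\|P_\lambda F\|_4,\qquad c_\lambda=\delta^{-1/4}\lambda^{-1/3}\min\{1,\delta\lambda\}.$$
By dilation, $\|\mathcal L^k_\delta P_{2^{-k}\lambda}F\|_4\lesssim c_\lambda\|P_{2^{-k}\lambda}F\|_4$ for all $k$.

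Each oscillation is a continuous seminorm on $L^4$, so
$$\mathcal L_\delta F\le\sum_{\lambda\in2^{\mathbb Z}}\Big(\sum_k\big(\mathcal L^k_\delta P_{2^{-k}\lambda}F\big)^4\Big)^{1/4}.$$
Interpolation between $L^2$ and $L^\infty$ gives $\sum_\mu\|P_\mu F\|_4^4\lesssim\|F\|_4^4$. Since $\sum_\lambda c_\lambda\lesssim\delta^{1/12}$, the lemma follows. ∎

**Proposition 10.** *For $s<p<\infty$ there is $\kappa=\kappa(n,p)>0$ such that $\|\mathcal TF\|_p\lesssim\delta^\kappa\|F\|_p$.*

*Proof.* For $p\ge4$, use $\mathcal T\le4\mathcal L_\delta$ and interpolate Lemma 9 with the bound $\|\mathcal L_\delta F\|_\infty\le4\|F\|_\infty$.

For $s<p<4$, let $K=\delta^{-1/12}$ and split $F$ at height $K\alpha$. By (5.2) and Lemmas 8 and 9,
$$|\{\mathcal TF>5\alpha\}|\lesssim\frac{\log(1/\delta)}{\alpha^s}\int_{|F|>K\alpha}|F|^s+\frac{\delta^{1/3}}{\alpha^4}\int_{|F|\le K\alpha}|F|^4.$$
Integrating against $\alpha^{p-1}d\alpha$ yields
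$$\|\mathcal TF\|_p^p\lesssim\big(\log(1/\delta)K^{s-p}+\delta^{1/3}K^{4-p}\big)\|F\|_p^p=\big(\log(1/\delta)\,\delta^{(p-s)/12}+\delta^{p/12}\big)\|F\|_p^p.$$
This proves the proposition. ∎

*Proof of Theorem 1(a).* Let $p_0<p<\infty$. Propositions 3 and 10 prove the inequality when $\Omega$ is bounded and $0\le f\in C_c^\infty(\mathbb R^n)$, with a constant independent of $\Omega$.

Now let $\Omega$ be arbitrary and $f\in W^{1,p}(\Omega)$. Since $|\nabla|f||=|\nabla f|$ almost everywhere, we may assume $f\ge0$.

First, $S_\Omega f\in L^p_{\rm loc}(\Omega)$. If $\Omega\ne\mathbb R^n$, this follows from (1.1). If $\Omega=\mathbb R^n$, use (1.1) for radii at most $1$. For $r\ge1$, Hölder's inequality gives
$$A_rf(x)\le\int_r^{r+1}A_t(f+|\nabla f|)(x)\,dt\lesssim\|f\|_{W^{1,p}}.$$

Choose bounded open sets $\Omega_i\Subset\Omega$ increasing to $\Omega$. For fixed $i$, mollification and a cutoff give $0\le f_\varepsilon\in C_c^\infty(\mathbb R^n)$ with $f_\varepsilon\to f$ in $W^{1,p}(\Omega_i)$. By (1.1), $S_{\Omega_i}f_\varepsilon\to S_{\Omega_i}f$ in $L^p(\Omega_i)$. Weak compactness in $L^p$ then shows that $S_{\Omega_i}f\in W^{1,p}(\Omega_i)$ and
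$$\|\nabla S_{\Omega_i}f\|_{L^p(\Omega_i)}\le C(n,p)\|\nabla f\|_{L^p(\Omega)}.$$
Finally, $S_{\Omega_i}f$ increases pointwise to $S_\Omega f$, and hence converges to it in $L^p_{\rm loc}(\Omega)$. A second application of weak compactness completes the proof. ∎

## 6. Proof of Theorem 1(b)

We place identical bumps at integer points of a line. The maximal function nearly doubles whenever its center is equidistant from two of the nearest bumps. To make this happen often and at many scales, we put the bumps on a random Cantor set of dimension $1/2$.

### A random set with large sumsets

Let $\Lambda_0=\{0\}$. Given the law of $\Lambda_k$, take independent copies $\Lambda',\Lambda''$ of it, and an independent integer $X$ uniformly distributed in $[4^k,2\cdot4^k)$. Set
$$\Lambda_{k+1}=\Lambda'\cup(\max\Lambda'+X+\Lambda'').$$
By induction, $\Lambda_k\subset\mathbb Z\cap[0,4^k]$, $\min\Lambda_k=0$ and $\#\Lambda_k=2^k$.

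For $k<m$, the set $\Lambda_m$ consists of $2^{m-k}$ consecutive *blocks of level $k$*, which are translates of independent copies of $\Lambda_k$. The open interval between the two halves of a block of level $k+1$ is a *gap of level $k$*. There are $2^{m-k-1}$ such gaps, each of length in $[4^k,2\cdot4^k)$. Distinct gaps, of any levels, are disjoint.

**Lemma 11.** *If $Y$ and $Z$ are independent copies of $\Lambda_k$, then $\mathbb E\,\#(Y+Z)\gtrsim4^k/(k+1)$.*

*Proof.* Let $\rho(z)=\mathbb E\,\#\{(a,a')\in\Lambda_k^2:a-a'=z\}$. The function $\rho$ is even, $\rho(0)=2^k$, and $\rho(z)=0$ for $|z|>4^k$.

Label the points of $\Lambda_k$ in increasing order. For $0\le j<k$, there are $2^{k-j-1}4^j$ unordered pairs of labels whose smallest common block has level $j+1$. The distance within such a pair lies in $[4^j,4^{j+1}]$. It equals the length of the level-$j$ gap of that block plus a quantity independent of this length. So it takes any given value with probability at most $4^{-j}$. For $z\ge1$ we obtain
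$$\rho(z)\le\sum_{j:\ 4^j\le z\le4^{j+1}}2^{k-j-1}\le2^{k+1}z^{-1/2}.$$

Let $E$ be the number of solutions of $a+b=a'+b'$ with $a,a'\in Y$ and $b,b'\in Z$. By independence,
$$\mathbb E\,E=\sum_z\rho(z)^2\lesssim(k+1)4^k.$$
The Cauchy–Schwarz inequality gives $\#(Y+Z)\ge16^k/E$, and Jensen's inequality finishes the proof. ∎

### The counterexample on $\mathbb R^n$

Fix a nonzero radial function $0\le\varphi\in C_c^\infty(B(0,1/10))$, and write $S\varphi(x)=\Gamma(|x|)$. As $R\to\infty$, the spheres with center $Re_1$ and radius $R-t$ converge smoothly on $B(0,1)$ to the hyperplanes $\{y_1=t\}$, uniformly for $|t|\le1/10$. Hence
$$\lim_{R\to\infty}R^{n-1}\Gamma(R)=\frac1{|\mathbb S^{n-1}|}\max_t\int_{\{y_1=t\}}\varphi>0.$$
Normalize $\varphi$ so that this limit is $1$. Fix an integer $\ell\ge1$ so large that, with $\eta=2\cdot4^{-\ell}\le1/2$, the following hold for every $R\ge4^\ell/2$:
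$$\Gamma(t)\ge\tfrac78R^{1-n}\quad\text{for }R\le t\le(1+2\eta)R,\qquad\Gamma(t)\le\tfrac54R^{1-n}\quad\text{for }t\ge(1-\eta)R.\tag{6.1}$$

For large $m$ define
$$f(x)=\sum_{a\in\Lambda_m}\varphi(x-ae_1).$$
Then $\|f\|_{W^{1,p}}^p\lesssim2^m$, and $Sf$ is Lipschitz.

Consider a gap $(c-R,c+R)$ of level $k$, where $\ell\le k<m$. Thus $4^k/2\le R<4^k$. Let $Y$ and $Z$ be the blocks of level $k-\ell$ immediately to its left and right. Their diameters are at most $4^{k-\ell}$, and $1\le4^{k-\ell}\le\eta R$.

Take $a\in Y$ and $b\in Z$, and put $s=(a+b)/2$. Both $s$ and $s+1/4$ lie within $\eta R$ of $c$. Let $x'\in\mathbb R^{n-1}$ satisfy $|x'|\le\eta R$. We compare $Sf$ at $(s,x')$ and at $(s+1/4,x')$.

The point $(s,x')$ has the same distance $t\in[R,(1+2\eta)R]$ from $ae_1$ and $be_1$. Since $\varphi$ is radial, a single radius is optimal for both bumps. By (6.1),
$$Sf(s,x')\ge2\Gamma(t)\ge\tfrac74R^{1-n}.\tag{6.2}$$

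Since $s\in\frac12\mathbb Z$, the numbers $|s+1/4-a'|$, $a'\in\Lambda_m$, differ pairwise by at least $1/2$. Each is at least $(1-\eta)R\ge|x'|$. The function $u\mapsto(u^2+|x'|^2)^{1/2}$ has derivative at least $1/\sqrt2$ for $u\ge|x'|$. So the distances from $(s+1/4,x')$ to the points $a'e_1$ differ pairwise by more than $1/5$. Every sphere centered at $(s+1/4,x')$ therefore meets the support of at most one bump. By (6.1),
$$Sf(s+\tfrac14,x')\le\tfrac54R^{1-n}.\tag{6.3}$$

Combining (6.2) and (6.3) with Hölder's inequality, we find
$$\int_{|x'|\le\eta R}\int_s^{s+1/4}|\partial_1Sf|^p\,dx_1\,dx'\gtrsim R^{n-1}R^{-(n-1)p}\gtrsim4^{-k(n-1)(p-1)}.$$
If $p\le p_0$, then $(n-1)(p-1)\le1/2$, so this is $\gtrsim2^{-k}$.

The gap contains $\#(Y+Z)$ disjoint intervals $[s,s+1/4]$ of this kind. Translating $Y$ and $Z$ does not change $\#(Y+Z)$, so Lemma 11 gives $\mathbb E\,\#(Y+Z)\gtrsim4^k/(k+1)$. All the cylinders used above lie in the ball $B_m=B(0,2\cdot4^m)$. Summing over all gaps of levels $\ell\le k<m$ gives
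$$\mathbb E\int_{B_m}|\partial_1Sf|^p\gtrsim\sum_{k=\ell}^{m-1}2^{m-k}\cdot\frac{4^k}{k+1}\cdot2^{-k}\gtrsim2^m\log m.$$
Thus for every large $m$, some realization of $\Lambda_m$ satisfies
$$\|\nabla Sf\|_{L^p(B_m)}^p\gtrsim(\log m)\,\|f\|_{W^{1,p}}^p.\tag{6.4}$$
This proves (b) for $\Omega=\mathbb R^n$.

### General open sets

The support of $f$ lies in $B_m$. A sphere centered in $B_m$ that meets this support bounds a closed ball contained in $B(0,7\cdot4^m)$. Choose $x_0\in\Omega$ and $0<\varepsilon\le1$ with $B(x_0,7\cdot4^m\varepsilon)\subset\Omega$, and put $f_\varepsilon(x)=f((x-x_0)/\varepsilon)$.

Then $0\le f_\varepsilon\in C_c^\infty(\Omega)$, and $S_\Omega f_\varepsilon(x_0+\varepsilon x)=Sf(x)$ for $x\in B_m$. By (6.4),
$$\|\nabla S_\Omega f_\varepsilon\|_{L^p(\Omega)}^p\gtrsim(\log m)\,\varepsilon^{n-p}\|f\|_{W^{1,p}}^p\ge(\log m)\,\|f_\varepsilon\|_{W^{1,p}(\Omega)}^p.$$
Letting $m\to\infty$ completes the proof of Theorem 1. ∎
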